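# Homology of maps of the two-sphere with bounded energy or nearly prescribed Jacobian

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $\sigma$ be an area form on $S^2$. Coffey showed that families of maps $f\colon S^2\to S^2$ with prescribed Jacobian $f^*\sigma=\mu$ can carry topology which no $h$-principle predicts, and that in his example this topology is quantized. We show that, for every form $\mu$ with the correct integral, the maps which solve the equation up to an error in $L^1$ have the homotopy type of a sublevel set of the Dirichlet energy.

We then compute the rational homology of *all* sublevel sets of the energy, together with the maps between them. The Betti numbers are the coefficients of an explicit infinite product. For maps of degree one, the top Betti number at the $b$-th level is the number of partitions of $b$. Every rational class which dies does so at the next level. We also show that the lowest sublevel set is homotopy equivalent to the space of rational maps, and that the homology version of Segal's theorem extends to every level.

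## 1 Introduction

Let $M$ and $N$ be two copies of the round sphere of area 1, with area form $\sigma$. Given a 2-form $\mu$ on $M$, Arnold's problem asks for a map $f\colon M\to N$ with

$$f^*\sigma=\mu.$$

By a theorem of Eliashberg and Gromov [GE73], when $\mu$ changes sign the only obstructions to finding one solution are topological. Coffey [Cof05] discovered that families of solutions behave differently. His forms $\mu_\kappa$ have integrals $\pm\kappa$ on two hemispheres and vanish to high order between them. The homotopy type of the space of solutions is constant for $\kappa<1$, and a new loop appears at $\kappa=1$.

One would like to know what this quantized topology is, for larger $\kappa$, for other degrees and for other forms. We answer this question for maps which solve the equation up to an arbitrarily small error in $L^1$. *Their topology is that of the sublevel sets of the Dirichlet energy, and its Betti numbers count partitions.*

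**Why should the energy appear?** The form $\mu$ fixes the area $A(f)=\int|f^*\sigma|$ of a solution. The area is the average number of preimages of a point, so a bound on it forces some value to be taken only a few times. This drives Coffey's example, where no solution is surjective for $\kappa<1$. The area is also the infimum of the energy $E(f)=\frac12\int|df|^2$ over all reparametrizations of $f$. We are thus led to the Morse theory of $E$.

This is a standard example of the failure of Morse theory. On the space $\mathrm{Map}_d$ of maps of degree $d\ge0$, the only critical points of $E$ are its minima, the rational maps $\mathrm{Rat}_d$ [EW76]. Yet $\mathrm{Map}_d$ has homology in infinitely many dimensions. The missing topology is created by bubbling [SU81], and the interaction of holomorphic with antiholomorphic bubbles is delicate [Top04]. The classical positive result compares the minima with the whole space.

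**Theorem 1.1. (Segal [Seg79]; Cohen–Cohen–Mann–Milgram [CCMM91])** *Let $\mathrm{Rat}^*_n\subset\Omega^2_nS^2$ be the based rational maps and the based continuous maps of degree $n\ge1$. The pair $(\Omega^2_nS^2,\mathrm{Rat}_n^*)$ is $n$-connected, and both spaces have the rational homology of a circle.*

Much less was known between these two ends. In [Cof04] Coffey proved that the sublevel sets of the area are quantized, and that they are homotopy equivalent to spaces of maps with symplectic graph. For maps of the sphere he computed the lowest level in degrees 0 and 1. We know of no earlier computation at a higher level. The general problem of describing sublevel sets in mapping spaces goes back to Gromov. For the Lipschitz constant, Block, Manin and Weinberger [BMW25] bound how long their homology classes can persist. For the energy on $\mathrm{Map}_d$ we will find the birth and the death of every rational class.

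## 2 Homology of the sublevel sets

**Notation 2.1.** *$\mathrm{Map}_d$ is the space of $C^\infty$ maps $M\to N$ of degree $d$. For a 2-form $\alpha$ we write $\|\alpha\|=\int|\alpha|$. The **level** of a real number $\lambda>0$ is the integer $b$ with*

$$b<\lambda\le b+1.$$

**Definition 2.2.** *Let $d\ge0$, and let $\lambda>0$ have level $b$. We consider the following subspaces of $\mathrm{Map}_d$:*

1. *$\mathcal E_d^\lambda$: the maps with $E(f)<d+2\lambda$.*
2. *$\mathcal A_d^\lambda$: the maps with $A(f)<d+2\lambda$.*
3. *$\mathcal G_d^\lambda$: the maps with $f^*\sigma>-\lambda\sigma$. Their graphs are symplectic for $\lambda\sigma\oplus\sigma$.*
4. *$\mathcal M_\mu^\varepsilon$: the maps with $\|f^*\sigma-\mu\|<\varepsilon$. Here $\varepsilon>0$, and $\mu$ is any smooth 2-form with $\int\mu=d$.*
5. *$\mathcal{NS}_d^b$: the maps which have a regular value with at most $d+2b$ preimages.*

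**Theorem 2.3. (Model spaces)** *Suppose that $\|\mu\|+\varepsilon=d+2\lambda$. Then $\mathcal E^\lambda_d$, $\mathcal A^\lambda_d$, $\mathcal G^\lambda_d$ and $\mathcal M_\mu^\varepsilon$ lie in $\mathcal{NS}^b_d$, and each inclusion is a homotopy equivalence.*

The statements about $\mathcal A_d^\lambda$ and $\mathcal G_d^\lambda$ are due to Coffey [Cof04]. Our main theorem computes the common rational homology of these spaces.

**Definition 2.4.** *For $d\ge1$ put*

$$\Pi_d=\prod_{j\ge d}\frac{1+yq^{j+1}}{1-q^j}.$$

*Define polynomials $\zeta_d^b(y)$ by*

$$\sum_{b\ge0}\zeta_0^b\,q^b=\Pi_1,\qquad \sum_{b\ge0}\zeta_d^b\,q^b=\frac{\Pi_d-1}{1+yq}\quad(d\ge1).$$

**Theorem 2.5. (Betti numbers)** *Let $\lambda$ have level $b$.*

1. *The rational Poincaré polynomial of $\mathcal E_d^\lambda$ is*

$$\begin{aligned}&(1+t^3)\left(1+t^{4b}\zeta_d^b(t^{-3})\right)&&\text{if } d\ge1,\\ &(1+t^2)\left(1+t+t^{4b}\zeta_0^b(t^{-3})\right)&&\text{if } d=0 \text{ and } b\ge1.\end{aligned}$$

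2. *In these cases $H_*(\mathcal E_d^\lambda;\mathbb Q)\to H_*(\mathrm{Map}_d;\mathbb Q)$ is onto, and its kernel maps to zero in $H_*(\mathcal E_d^{\lambda+1};\mathbb Q)$.*

Setting $y=0$ shows that, for $b\ge\max(d,1)$, the top Betti number is the number of partitions of $b$ into parts of size at least $d$. For example, $d=1$ and $b=4$ give $(1+t^3)(1+t^{13}+5t^{16})$.

**Theorem 2.6. (Segal's theorem at every level)** *Let $d\ge0$, and let $\lambda$ have level $b$.*

1. *If $b=0$, then $\mathrm{Rat}_d\hookrightarrow\mathcal E_d^\lambda$ is a homotopy equivalence.*
2. *$H_i(\mathrm{Map}_d,\mathcal E_d^\lambda;\mathbb Z)=0$ for $i\le d+2b$.*
3. *$H_i(\mathcal E_d^\lambda;\mathbb Z)=0$ for $i>2d+6b+2$.*

For Coffey's forms $\mu_\kappa$ and small $\varepsilon$, the level is $\lfloor\kappa\rfloor$. Thus $\mathcal M^\varepsilon_{\mu_\kappa}\simeq S^2$ for $\kappa<1$, while for $1\le\kappa<2$ the Poincaré polynomial is $(1+t^2)(1+t+t^4)$.

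Parts 2 and 3 immediately show that the energy needed to represent a homology class grows linearly with its dimension:

**Corollary 2.7.** *Let $\xi\in H_k(\mathrm{Map}_d;\mathbb Z)$ be nonzero, and let $w(\xi)$ be the infimum of the numbers $L$ such that $\xi$ is carried by $\{E<L\}$. Then*

$$\frac{k-2}{3}\le w(\xi)\le\max(d,k+1).$$

### 2.1 Strategy for computing the homology

We do not analyze bubble trees of the energy. We regard each map as a solution of Gromov's equation $\bar\partial f=\nu(\cdot,f)$. A map lies in $\mathcal E_d^\lambda$ exactly when $\nu$ can be chosen in a certain convex set $\mathcal P^\lambda$.

We stratify $\mathcal P^\lambda$ by the lowest degree $-j$ of a solution. Over each stratum, the solutions of degree $d$ form a bundle whose fiber is a space of rational functions. For $j\geq 1$ the stratum is itself a sublevel set of the energy in degree $-j$, up to homotopy. Reversing orientation turns it into a sublevel set in degree $j$ *of level $b-j$*. Since $\mathcal P^\lambda$ is contractible, these strata also determine the cohomology of the open stratum. This gives an induction on $b$. Over $\mathbb Q$ it can be carried out exactly, because the classes which occur at each step have dimensions congruent modulo 3.

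The stratification is modeled on the one used by Abreu and McDuff [Abr98, AM00] for almost complex structures on $S^2\times S^2$. Solving for an open stratum is the method of Atiyah and Bott [AB83]. The identity obtained by reversing orientation appears in [Cof04, Corollary 2.8], and Coffey also combined it there with $J$-holomorphic spheres, to study sections of symplectic fibrations.

#### 2.1.1 Conventions

All homotopy equivalences are weak. To prove that $X\subset Y$ is one, we deform an arbitrary family $f\colon(D^k,\partial D^k)\to(Y,X)$, $k\ge0$, through maps of pairs until it lies in $X$. We write $f_s$ for the map at $s\in D^k$. Cohomology has arbitrary constant coefficients unless we specify them.

## 3 Construction of model spaces

In this section we prove Theorem 2.3.

### 3.1 Area, energy and symplectic graphs

The following is the method of [Cof04].

**Lemma 3.1.** *Let $\mathrm{Diff}^+(S^2)$ act on $\mathrm{Map}_d$ by $\phi\cdot f=\phi\circ f$ or by $\phi\cdot f=f\circ\phi^{-1}$. Let $X\subset Y\subset \mathrm{Map}_d$, with $Y$ invariant. Let $c\mapsto\phi_c$ be a continuous map from a convex set $\mathcal V$ to $\mathrm{Diff}^+(S^2)$, with $\phi_{c_0}=\mathrm{id}$. Suppose each $f\in Y$ is assigned a nonempty convex set $\mathcal V(f)\subset\mathcal V$ such that:*

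1. *The condition $c\in\mathcal V(f)$ is open in $f$, and implies $\phi_c\cdot f\in X$.*
2. *$c_0\in\mathcal V(f)$ whenever $f\in X$.*

*Then $X\hookrightarrow Y$ is a homotopy equivalence.*

**Proof.** Given a family $f_s$, a partition of unity gives a continuous choice $c(s)\in\mathcal V(f_s)$. The required homotopy is $\phi_{(1-t)c_0+tc(s)}\cdot f_s$. □

We apply this three times.

**The inclusion $\mathcal A_d^\lambda\subset\mathcal{NS}_d^b$.** Let $\mathcal V$ be the positive area forms of total area 1. Moser's Lemma provides $\phi_c$ with $\phi_c^*\sigma=c$. Then

$$A(\phi_c\circ f)=\int_N\#f^{-1}(p)\,c$$

is linear in $c$. Let $\mathcal V(f)$ be the set where it is less than $d+2\lambda$. The regular values form an open set of full measure, on which $\#f^{-1}$ is locally constant and congruent to $d$ modulo 2. So $\mathcal V(f)$ is nonempty exactly when $f\in\mathcal{NS}_d^b$.

**The inclusion $\mathcal G_d^\lambda\subset\mathcal A_d^\lambda$.** Use the same $\phi_c$ in the domain, and let $\mathcal V(f)=\{c:f^*\sigma>-\lambda c\}$. This is nonempty exactly when the negative part of $f^*\sigma$ has mass less than $\lambda$, that is, when $A(f)<d+2\lambda$.

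**The inclusion $\mathcal E_d^\lambda\subset\mathcal A_d^\lambda$.** This is the usual almost conformal reparametrization, as in [CM08]. Let $\mathcal V$ be the smooth fields of positive symmetric endomorphisms $c$ of $TM$ with $\det c\ge1$. It is convex because $\sqrt{\det}$ is concave. Let $\phi_c$ be the conformal diffeomorphism from the metric $\langle c^{-1}\cdot,\cdot\rangle$ to the round metric which fixes three given points. It depends continuously on $c$ [ES70]. With $h=df^{T}df$,

$$E(f\circ\phi_c^{-1})=\frac12\int\frac{\mathrm{tr}(ch)}{\sqrt{\det c}}\,\sigma\le\frac12\int\mathrm{tr}(ch)\,\sigma.$$

Let $\mathcal V(f)$ be the set where the right side is less than $d+2\lambda$. For $c=\sqrt{\det(h+\delta)}\,(h+\delta)^{-1}$ the right side is at most $\int\sqrt{\det(h+\delta)}\,\sigma$. This tends to $A(f)$ as $\delta\to0$, so $\mathcal V(f)$ is nonempty for $f\in\mathcal A_d^\lambda$.

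### 3.2 Maps with nearly prescribed Jacobian

Let $\mathcal W$ be the maps in $\mathrm{Map}_d$ with $\big|A(f)-\|\mu\|\big|<\varepsilon$. Then $\mathcal M_\mu^\varepsilon\subset\mathcal W\subset\mathcal A_d^\lambda$. We treat these inclusions in turn, beginning with the second.

**Lemma 3.2. (Adding area)** *The inclusion $\mathcal W\hookrightarrow\mathcal A_d^\lambda$ is a homotopy equivalence.*

**Proof.** Precompose a family $f_s$ with a homotopy, through maps of nonnegative Jacobian, from the identity to a map which collapses a disc $D$. This does not change the area. Now $f_s$ is constant on $D$. Since $D^k$ is contractible, we can continuously choose rotations $O_s$ carrying the north pole to $f_s(D)$.

There is a continuous path of maps $g_r\colon D\to N$, $r\ge0$, equal to the north pole near $\partial D$, with $g_0$ constant and $A(g_r)=r$. To build it, take a bump function $\chi$ of the radius, supported in an annulus, which rises to 1 and then falls. Send the point $(\rho,\theta)$ to the point with polar angle $\tau\chi(\rho)$ and longitude $\theta$. The area is $\int_0^\tau|\sin x|\,dx$, and we use it as the parameter.

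Replace $f_s|_D$ by $O_sg_{tr(s)}$, where $r(s)=\max(0,\|\mu\|-A(f_s))$ and $t\in[0,1]$. The area only moves towards $\|\mu\|$, and at $t=1$ every map lies in $\mathcal W$. □

**Lemma 3.3. (Moving area)** *The inclusion $\mathcal M_\mu^\varepsilon\hookrightarrow\mathcal W$ is a homotopy equivalence.*

**Proof.** We rearrange the Jacobian by permuting small rectangles, as one does to approximate measure preserving maps by diffeomorphisms [BG03]. We arrange that the good rearrangements form a convex set.

Given a family $f_s$, put $\alpha_s=f_s^*\sigma$. Choose $\delta>0$ such that

$$\big|\|\alpha_s\|-\|\mu\|\big|<\varepsilon-6\delta\ \text{ on } D^k,\qquad \|\alpha_s-\mu\|<\varepsilon-6\delta\ \text{ on }\partial D^k.$$

Slightly shrinking the cells of a fine grid in equal-area coordinates gives disjoint rectangles $Q_1,\dots,Q_n\subset M$. Let $\omega_i$ be $\sigma|_{Q_i}$, scaled to have mass 1 and extended by zero. Put $a_i=\int_{Q_i}\alpha_s$ and $m_i=\int_{Q_i}\mu$. By uniform continuity we can arrange that, for all $s$,

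$$\Big\|\alpha_s-\sum a_i\omega_i\Big\|<\delta,\qquad\Big\|\mu-\sum m_i\omega_i\Big\|<\delta.$$

**Choosing a plan.** A *plan* is a pair $\pi=(\theta,\eta)$ of nonnegative $n\times n$ matrices with $\sum_j\theta_{ij}=1$ and $\sum_i\eta_{ij}=1$. Its *cost* is

$$\Delta_s(\pi)=\sum_{i,j}|\theta_{ij}a_i-\eta_{ij}m_j|,$$

a convex function of $\pi$.

Let $a_i^\pm$, $m_j^\pm$ be the positive and negative parts, with sums $a^\pm$, $m^\pm$. Set $\theta_{ij}=m_j^\pm/m^\pm$ if $\pm a_i>0$, and $\eta_{ij}=a_i^\pm/a^\pm$ if $\pm m_j>0$. Fill in arbitrarily any row or column which this leaves undefined. Then

$$\Delta_s(\pi)\le|a^+-m^+|+|a^--m^-|=\max\Big(\Big|\sum|a_i|-\sum|m_j|\Big|,\ \Big|\sum a_i-\sum m_j\Big|\Big)<\varepsilon-4\delta,$$

where we used $\int\alpha_s=\int\mu$. By a small perturbation and a partition of unity, there is a continuous family $\pi(s)$ of plans with positive entries and $\Delta_s(\pi(s))<\varepsilon-3\delta$.

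Fix $0<\kappa<1$ with $4\kappa(\|\alpha_s\|+\|\mu\|)<\delta$ for all $s$. Let $\pi_0$ be the plan whose off-diagonal entries all equal $\kappa/n$. Comparing it with the pair of identity matrices gives $\Delta_s(\pi_0)<\varepsilon-3\delta$ for $s\in\partial D^k$.

**Realizing a plan.** Give each $Q_i$ width 1. For a positive plan, place vertical strips $S_{i1},\dots,S_{in}$ of widths $(1-\kappa)\theta_{ij}$ in $Q_i$, with $n+1$ equal gaps. In the same way place strips $S'_{1j},\dots,S'_{nj}$ of widths $(1-\kappa)\eta_{ij}$ in $Q_j$. Say that $\phi\in\mathrm{Diff}^+(M)$ *realizes* the plan if it carries each $S'_{ij}$ to $S_{ij}$ by the obvious affine map. Comparing the forms on the strips and off them, we then have

$$\|\phi^*\alpha_s-\mu\|\le2\delta+(1-\kappa)\Delta_s(\pi)+\kappa\Big(\sum|a_i|+\sum|m_j|\Big)<\Delta_s(\pi)+3\delta.\tag{3.1}$$

For $\pi_0$ we have $S_{ii}=S'_{ii}$. The complement of these diagonal strips is connected. So there is an isotopy $\psi_t$, fixed on them, from the identity to a diffeomorphism realizing $\pi_0$. The diagonal strips have width at least $1-2\kappa$, and hence $\|\psi_t^*\alpha_s-\alpha_s\|<3\delta$. By isotopy extension over the convex set of positive plans, $\psi_1$ extends to a continuous family $\phi_\pi$ such that $\phi_\pi$ realizes $\pi$.

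Now follow the homotopy $f_s\circ\psi_t$ by the homotopy $f_s\circ\phi_{(1-t)\pi_0+t\pi(s)}$. Neither changes the area. By (3.1) and convexity of the cost, the boundary remains in $\mathcal M_\mu^\varepsilon$, and the whole family ends there. □

This completes the proof of Theorem 2.3.

## 4 Perturbed Cauchy–Riemann equations

From now on we allow any $d\in\mathbb Z$ and $\lambda\in\mathbb R\cup\{\infty\}$ in the definition of $\mathcal E_d^\lambda$. Using the operator norm, $E(f)=d+2\int|\bar\partial f|^2\sigma$. Thus $\mathcal E_d^\lambda$ is defined by $\int|\bar\partial f|^2\sigma<\lambda$, and it is empty for $\lambda\le0$. Composition with a reflection preserves $E$, so it gives homeomorphisms

$$\mathcal E_{-j}^\lambda\cong\mathcal E_j^{\lambda-j}.\tag{4.1}$$

### 4.1 Maps of bounded energy solve equations from a convex set

**Definition 4.1.** *Let $\mathcal P$ be the vector space of smooth families of complex antilinear maps $\nu(z,w)\colon T_zM\to T_wN$. Let $\mathcal S_d(\nu)$ be the set of degree $d$ solutions of*

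$$\bar\partial f(z)=\nu(z,f(z)),\tag{4.2}$$

*and let $\mathcal Z_d=\{(\nu,f):f\in\mathcal S_d(\nu)\}$. Put*

$$\mathcal P^\lambda=\Big\{\nu:\int_M\max_w|\nu(z,w)|^2\,\sigma<\lambda\Big\}.$$

*This is an open convex set. We write $\mathcal Z_d^\lambda$ for the part of $\mathcal Z_d$ over it.*

**Lemma 4.2.** *For all $d\in\mathbb Z$ and $0<\lambda\le\infty$, the projection $\mathcal Z_d^\lambda\to\mathcal E_d^\lambda$ is a homotopy equivalence.*

**Proof.** The projection lands in $\mathcal E_d^\lambda$ by (4.2). Cutting off parallel transport along short geodesics gives a smooth family of complex linear maps $P_{w,w'}\colon T_{w'}N\to T_wN$ of norm at most 1, with $P_{w,w}=\mathrm{id}$. Then $\nu_f(z,w)=P_{w,f(z)}\circ\bar\partial f(z)$ defines a continuous section of the projection. The fibers are convex, so $\mathcal Z_d^\lambda$ retracts linearly onto this section. □

### 4.2 The strata are sublevel sets of lower level

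The graphs of solutions of (4.2) are the holomorphic sections of $M\times N\to M$ for the almost complex structure $J_\nu(u,v)=(iu,\,iv+2\nu(iu))$. The projection to $M$ is holomorphic, and $J_\nu$ is tamed by $C\sigma\oplus\sigma$ for large $C$. We use four standard facts [Gro85, HLS97, MS12].

**(G1) Positivity of intersections.** Distinct solutions $f,g$ agree at finitely many points. Near such a point $z_1$, the distance between $f(z)$ and $g(z)$ is comparable to $|z-z_1|^k$, where $k\ge1$ is the local intersection number. These numbers add up to $\deg f+\deg g$.

**(G2) Compactness.** Let $\nu_n\to\nu$ and $f_n\in\mathcal S_d(\nu_n)$. Either a subsequence converges in $C^\infty$, or fibers bubble off and $\mathcal S_e(\nu)\ne\emptyset$ for some $e<d$. If $f_n$ converges uniformly, it converges in $C^\infty$.

**(G3) Existence.** Let $e\ge0$. Any $2e+1$ points of $M\times N$ lie on the union of the graph of a solution of degree $e-k$ and at most $k$ fibers, for some $k\ge0$. (The relevant Gromov–Witten invariant is 1, as one sees at $\nu=0$.)

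**(G4) Automatic regularity.** The linearization $D_f$ of (4.2) at $f\in\mathcal S_d(\nu)$ is a real Cauchy–Riemann operator on $f^*TN$, of index $4d+2$. Every such operator is onto if $d\ge0$, and injective if $d<0$.

By (G3) there is always a solution of degree at most 0. By (G1) at most one solution has negative degree.

**Definition 4.3.** *We say that $\nu$ has **type** $j\geq 0$ if the lowest degree of a solution is $-j$. We write $\mathcal P_j$ and $\mathcal P_{\le j}$ for the sets of $\nu$ of type $j$ and of type at most $j$, and we put $\mathcal P_j^\lambda=\mathcal P_j\cap\mathcal P^\lambda$.*

By (4.1) the type is less than $\lambda$ on $\mathcal P^\lambda$, so it is locally bounded. By (G2), each $\mathcal P_{\le j}$ is then open.

**Proposition 4.4. (Strata)**

1. *For $j\ge1$, $(\mathcal P_j,\mathcal P_j^\lambda)\simeq(\mathrm{Map}_j,\mathcal E_j^{\lambda-j})$.*
2. *$(\mathcal P_0,\mathcal P_0^\lambda)\times S^2\simeq(\mathrm{Map}_0,\mathcal E_0^\lambda)$, by a map which does not depend on $\lambda$.*
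3. *For $j\ge1$, $\mathcal P_j$ is a locally flat, cooriented submanifold of $\mathcal P$ of codimension $4j-2$.*
4. *For $d\ge0$, the map $\mathcal Z_d\to\mathcal P$ is locally a projection $U\times\mathbb R^{4d+2}\to U$, with $U$ open.*

**Proof.** For $j\geq1$ the projection $\mathcal Z_{-j}\to\mathcal P_j$ is a bijection by (G1), and a homeomorphism by (G2). Now Lemma 4.2 and (4.1) give 1.

By (G1), $\mathcal Z_0$ lies over $\mathcal P_0$. Fix $z_0\in M$. The map $\mathcal Z_0\to\mathcal P_0\times N$ given by $(\nu,f)\mapsto(\nu,f(z_0))$ is injective by (G1) and surjective by (G3). It is a homeomorphism by (G2), and Lemma 4.2 gives 2.

For 3 and 4 we apply the implicit function theorem in Hölder completions. By elliptic regularity the resulting solutions are smooth and vary continuously in $C^\infty$. Statement 4 then follows from (G4).

For 3, let $(\nu_0,g_0)\in\mathcal Z_{-j}$. Choose a subspace $V\subset\mathcal P$ which restriction to the graph of $g_0$ maps isomorphically onto $\operatorname{coker}D_{g_0}$. Its dimension is $4j-2$. For $\nu$ near $\nu_0$ there is a unique small $v(\nu)\in V$ such that $\nu-v(\nu)$ has a solution near $g_0$. Uniqueness gives $v(\nu+v')=v(\nu)+v'$ for small $v'\in V$. Since $\mathcal Z_{-j}\cong\mathcal P_j$, the stratum is given near $\nu_0$ by $v=0$. Hence $\nu\mapsto(\nu-v(\nu),v(\nu))$ is a local homeomorphism to $\mathcal P_j\times V$.

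The normal space is $\operatorname{coker}D_{g_0}$. We orient it by deforming $D_{g_0}$ linearly to its complex linear part, through operators which are injective by (G4). □

### 4.3 Over each stratum the solutions are rational functions

**Definition 4.5.** *Let $m\ge n\ge0$. Let $R_{m,n}$ be the space of pairs $(p,q)$ of binary forms of degrees $m,n$ with no common zero, up to a common scalar. We regard $p/q$ as a holomorphic section of the sphere bundle $\mathcal O(m-n)\cup\infty$ over $M$. Let $\Gamma_{m,n}$ be the component of the space of continuous sections which contains $R_{m,n}$.*

For $m\ge1$, $R_{m,n}$ is the complement of a hypersurface in $\mathbb{CP}^{m+n+1}$, and $R_{m,0}=\mathbb C^{m+1}$. We deduce the next lemma from Theorem 1.1 in the Appendix (6.2).

**Lemma 4.6.** *$H^i(\Gamma_{m,n},R_{m,n})=0$ for $i\le n$. If $n\ge1$, then $H^*(\Gamma_{m,n},R_{m,n};\mathbb Q)=0$.*

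Let $\mathcal C_d\simeq\mathrm{Map}_d$ be the space of continuous maps of degree $d$. By (G2), $\mathcal Z_d$ is a subspace of $\mathcal P\times\mathcal C_d$.

**Proposition 4.7. (Fibers)** *Let $d\ge1$.*

1. *If $j>d$, then $\mathcal Z_d$ is empty over $\mathcal P_j$.*
2. *If $j\le d$, then over $\mathcal P_j$ it is a fiber bundle with fiber $R_{d+j,d-j}$. The inclusion $\mathcal S_d(\nu)\subset\mathcal C_d$ corresponds, up to homotopy, to $R_{d+j,d-j}\subset\Gamma_{d+j,d-j}$.*
3. *The local systems $H^*(\mathcal S_d(\nu))$ and $H^*(\mathcal C_d,\mathcal S_d(\nu))$ on $\mathcal P_j$ are constant.*

**Proof.** Statement 1 follows from (G1). For the rest we use a global form of the similarity principle of Carleman, Bers and Vekua.

**Frames.** A *frame* for $\nu\in\mathcal P_j$ is a smooth isomorphism of $M\times N\to M$ with $\mathcal O(2j)\cup\infty$, holomorphic on each fiber, in which the sections $0$ and $\infty$ solve (4.2). Any two disjoint solutions $g_\pm$ of degrees $\pm j$ give a frame, since the complement of $g_-$ is a line bundle of degree $2j$ with zero section $g_+$.

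For $j=0$, take two distinct solutions of degree 0. For $j\ge1$, let $g_-$ be the negative solution. Apply (G3) to $2j+1$ points in distinct fibers, none on $g_-$. Since $g_-$ and $2j$ fibers cannot contain them, we obtain another solution $g_+$ of degree at most $j$. By (G1) it has degree $j$ and is disjoint from $g_-$. By Proposition 4.4 and its proof, a frame extends continuously to nearby $\nu\in\mathcal P_j$.

In a frame, $J_\nu$ differs from the standard complex structure by a smooth $(0,1)$-form with values in vertical vectors. This form vanishes along $0$ and $\infty$, where the vector field $w\,\partial_w$ has simple zeros. Thus, away from these sections, (4.2) reads

$$\bar\partial f=a(z,f)\,f,$$

where the $(0,1)$-form $a$ is smooth and *bounded*. The bound is locally uniform in $\nu$.

**The correspondence.** Let $W=\{u\in W^{1,4}(M,\mathbb C):u(z_0)=0\}$. It embeds compactly in $C^0$. As $M$ has genus zero, $\bar\partial$ is an isomorphism from $W$ to the $(0,1)$-forms of class $L^4$. We claim that the relation

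$$f=e^us,\qquad u\in W,$$

is a bijection between the solutions $f\in\mathcal S_d(\nu)$ and the sections $s\in R_{d+j,d-j}$. If $j=d$, the zero section corresponds to itself, and we take $u=0$. Otherwise $f$ and $s$ meet $0$ and $\infty$ in finite sets.

Given $f$, put $u=\bar\partial^{-1}a(\cdot,f)$. Then $s=e^{-u}f$ is a continuous section which is holomorphic off a finite set, and so it is holomorphic. It is homotopic to $f$, so it has $d+j$ zeros and $d-j$ poles. Two sections related to the same $f$ differ by a holomorphic function equal to 1 at $z_0$, so $s$ and $u$ are unique.

Given $s$, the map $u\mapsto\bar\partial^{-1}a(\cdot,e^us)$ of $C^0(M)$ is continuous, by dominated convergence, and has precompact image. Schauder's theorem gives a fixed point $u$. Then $e^us$ is a $W^{1,4}$ solution of (4.2), and hence a smooth one.

Suppose that two different solutions were related to the same $s$. At each zero or pole of $s$ they would meet with multiplicity at least its order, and these orders add up to $2d$. Since both exponents vanish at $z_0$, the multiplicity at $z_0$ would be strictly greater than the order there, which may be 0. This contradicts (G1), and proves the claim.

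**Continuity.** The exponents $u$ are bounded in $W$, locally uniformly in $\nu$. Let $\nu_n\to\nu$ and $f_n=e^{u_n}s_n$, and suppose that either $f_n$ or $s_n$ converges. Every subsequence has a further subsequence along which $u_n$, $f_n$ and $s_n$ all converge uniformly. The limits are related, so the limit of either $f_n$ or $s_n$ determines the other. By (G2), the bijections therefore form local trivializations of $\mathcal Z_d$ over $\mathcal P_j$.

If $j<d$, the same argument shows that $u$ is continuous in $(\nu,s)$, and $e^{tu}s$ is the homotopy required in 2. If $j=d$ the fiber is contractible, and the homotopy exists trivially.

**Monodromy.** The frames for a fixed $\nu$ form a connected space. Indeed, $g_+$ ranges over $\mathcal S_j(\nu)\cong\mathbb C^{2j+1}$ if $j\ge1$, and $(g_+,g_-)$ ranges over pairs of distinct points of $S^2$ if $j=0$. The remaining freedom is the connected group $C^\infty(M,\mathbb C^*)$. So the induced identifications of cohomology do not depend on the frame. This proves 3. □

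## 5 Induction on the level

### 5.1 Filtering cochains by type

For a space $X$ over $\mathcal P$, let $F_k$ be the singular cochains on $X$ which vanish over $\mathcal P_{\le k}$. We call $F_{j-1}/F_j$ the *$j$-th piece*. Put $c_0=0$, and $c_j=4j-2$ for $j\ge1$.

**Lemma 5.1. (Thom isomorphism)** *Let $X$ be an open subset of $\mathcal P$, of $\mathcal P\times\mathcal C_d$ or of $\mathcal Z_d$, where $d\ge0$. The $j$-th piece of $C^*(X)$ is joined to $C^{*-c_j}(X|_{\mathcal P_j})$ by quasi-isomorphisms which commute with inclusions of such spaces.*

We recall the proof in the Appendix (6.1). By naturality the lemma also applies to relative cochains. Every simplex lies over some $\mathcal P_{\le k}$, and $c_j\to\infty$. Thus only finitely many pieces affect the cohomology in a given dimension.

Fix $\lambda$ of level $b$. We use two filtered complexes.

The first is $K=C^*(\mathcal P,\mathcal P^\lambda)$, which is acyclic. Its $j$-th piece has cohomology

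$$B_j=H^{*-c_j}(\mathcal P_j,\mathcal P_j^\lambda),$$

which is $H^{*-4j+2}(\mathrm{Map}_j,\mathcal E_j^{\lambda-j})$ for $j\ge1$. Put $T_k=H^*(F_kK)$. Since $K$ is acyclic,

$$B_0^i\cong T_0^{i+1}.\tag{5.1}$$

The second, for $d\ge1$, is the complex $K_d$ defined by the exact sequence

$$0\to K_d\to C^*(\mathcal P\times\mathcal C_d,\ \mathcal P^\lambda\times\mathcal C_d)\to C^*(\mathcal Z_d,\mathcal Z_d^\lambda)\to0.$$

The middle term is acyclic, so Lemma 4.2 gives

$$H^i(\mathrm{Map}_d,\mathcal E_d^\lambda)\cong H^{i+1}(K_d).\tag{5.2}$$

By Proposition 4.7, the cohomology of the $j$-th piece of $K_d$ is computed by a relative Serre spectral sequence with constant coefficients. Its $E_2$ term is

$$H^{*-c_j}\big(\mathcal P_j,\mathcal P_j^\lambda;\ H^*(\mathcal C_d,\mathcal S_d(\nu))\big).\tag{5.3}$$

### 5.2 Segal's theorem holds at every level

**Proof of Theorem 2.6.** If $b=0$, then $\mathcal P^\lambda\subset\mathcal P_0$. So $\mathcal Z_d^\lambda$ is a fiber bundle over a convex set, and its fiber over $\nu=0$ is $\mathrm{Rat}_d$. With Lemma 4.2 this proves 1.

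We prove 2 and 3 for cohomology with all coefficients, by induction on $b$, for all $d\ge0$ at once. Coefficients in $\mathbb Q/\mathbb Z$ then give the statements in homology.

Consider 2. For $1\le j\le b$, induction shows that $B_j$ vanishes below dimension

$$(4j-2)+j+2(b-j)+1\ \ge\ 2b+2j.$$

For $j>b$ it vanishes below $4j-2\ge2b+2j$. By (5.1), $B_0$ vanishes below $2b+1$, and Proposition 4.4 settles the case $d=0$. For $d\ge1$, the coefficients in (5.3) vanish below dimension $d-j+1$, by Lemma 4.6. Hence every piece of $K_d$ has no cohomology below $d+2b+2$. Now apply (5.2).

Consider 3. For $1\le j\le b$, induction shows that $H^{*-c_j}(\mathcal P_j^\lambda)$ vanishes above dimension

$$(4j-2)+2j+6(b-j)+2=6b.$$

Since $\mathcal P^\lambda$ is contractible, the same holds for $j=0$. The nonempty fibers of $\mathcal Z_d^\lambda$ are smooth affine varieties of complex dimension $2d+1$ if $d\ge1$, and are two-spheres if $d=0$. They have no cohomology above $2d+2$. So no piece of $C^*(\mathcal Z_d^\lambda)$ has cohomology above $2d+6b+2$. □

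### 5.3 Dimensions modulo 3 rule out cancellation

For the rest of this section coefficients are rational. The evaluation fibration $\mathrm{Map}_d\to S^2$ has fiber $\Omega_d^2S^2$, which is rationally a circle, and $\pi_1(\mathrm{Map}_d)=\mathbb Z/2d$ [Hu46]. Hence $\mathrm{Map}_d$ has Poincaré polynomial $1+t^3$ if $d\ne0$, and $(1+t)(1+t^2)$ if $d=0$. By Proposition 4.4, $\mathcal P_0$ has the cohomology of $S^1$, and every other $\mathcal P_j$ has that of $S^3$.

**Lemma 5.2.** *$H^*(\mathcal P,\mathcal P_{\le k})$ has Poincaré polynomial $t^{4k+2}$.*

**Proof.** This holds for $k=0$ because $\mathcal P$ is contractible. Let $k\ge1$. The group vanishes below dimension $c_{k+1}=4k+2$. For $i\ge4k+2$, induction and the exact sequence of a triple give

$$H^i(\mathcal P,\mathcal P_{\le k})\cong H^{i-1}(\mathcal P_{\le k},\mathcal P_{\le k-1})\cong H^{i-4k+1}(S^3).\qquad\square$$

Define polynomials $z_d^b(y)$, for $d,b\ge0$, by $z_d^b=0$ if $b<d$, and otherwise by

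$$\begin{aligned}z_d^b&=1+z_d^{b-d}+(1+y)\sum_{d<j\le b}z_j^{b-j}\qquad(d\ge1),\\ z_0^b&=1+(1+y)\sum_{0<j\le b}z_j^{b-j}.\end{aligned}\tag{5.4}$$

**Proposition 5.3.** *Put $y=t^{-3}$. For $d\ge1$, the Poincaré polynomial of $(\mathrm{Map}_d,\mathcal E_d^\lambda)$ is $(1+t^3)\,t^{4b+1}z_d^b$. That of $(\mathcal P_0,\mathcal P_0^\lambda)$ is $t^{4b+1}z_0^b$. In particular, both pairs have cohomology only in dimensions congruent to $b+1$ modulo 3.*

**Proof.** We use induction on $b$. For $1\le j\le b$, the inductive hypothesis shows that $B_j$ has Poincaré polynomial

$$t^{4j-2}(1+t^3)\,t^{4(b-j)+1}z_j^{b-j}=t^{4b+2}(1+y)\,z_j^{b-j}.$$

Since $\mathcal P^\lambda\subset\mathcal P_{\le b}$, Lemma 5.2 shows that $T_b$ has Poincaré polynomial $t^{4b+2}$.

*All of these classes have dimension congruent to $4b+2$ modulo 3.* A connecting homomorphism raises dimension by 1, so all connecting homomorphisms between them vanish. Thus, for $0\le k\le b$, the Poincaré polynomial of $T_k$ is

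$$t^{4b+2}\Big(1+(1+y)\sum_{k<j\le b}z_j^{b-j}\Big).\tag{5.5}$$

Taking $k=0$ and using (5.1) gives the statement about $\mathcal P_0$.

Now let $d\ge1$. By Lemma 4.6 and Proposition 4.7, over $\mathcal P_j$ the pair $(\mathcal C_d,\mathcal S_d(\nu))$ has Poincaré polynomial

$$0\ \text{ if } j<d,\qquad t^3\ \text{ if } j=d,\qquad 1+t^3\ \text{ if } j>d.$$

If $b<d$, only the first case occurs over $\mathcal P^\lambda$. Every piece of $C^*(\mathcal P^\lambda\times\mathcal C_d,\mathcal Z_d^\lambda)$ is then acyclic. Hence $H^*(\mathrm{Map}_d,\mathcal E_d^\lambda)=0$, as required.

Suppose that $b\ge d$. The pieces of $K_d$ with $j<d$ are acyclic. By (5.3), the $d$-th piece has cohomology $B_d$ shifted by 3, with Poincaré polynomial $(1+t^3)\,t^{4b+2}z_d^{b-d}$. Since $\mathcal Z_d$ lies over $\mathcal P_{\le d}$, the subcomplex $F_dK_d$ has cohomology $T_d\otimes H^*(\mathcal C_d)$.

Again all dimensions are congruent to $4b+2$, so these two contributions add. By (5.5) and (5.4), $H^*(K_d)$ has Poincaré polynomial $(1+t^3)\,t^{4b+2}z_d^b$. Now apply (5.2). □

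### 5.4 The recursion sums to an infinite product

**Lemma 5.4.** *$z_d^b=\zeta_d^b$ for all $d,b\ge0$.*

**Proof.** Put $z_d=\sum_bz_d^bq^b$. For $d\ge1$, (5.4) says that

$$(1-q^d)z_d=\frac{q^d}{1-q}+(1+y)\sum_{j>d}q^jz_j.\tag{5.6}$$

Subtracting the same equation for $d+1$ gives

$$(1-q^d)z_d=q^d+(1+yq^{d+1})z_{d+1}.$$

In terms of $G_d=1+(1+yq)z_d$, this becomes

$$(1-q^d)G_d=(1+yq^{d+1})G_{d+1}.$$

Since $G_d\equiv1$ modulo $q^d$, iteration gives $G_d=\Pi_d$. Finally, by (5.4), and by (5.6) for $d=1$,

$$z_0=\frac1{1-q}+(1+y)\sum_{j\ge1}q^jz_j=1+(1-q)z_1+(1+y)qz_1=G_1.\qquad\square$$

**Proof of Theorem 2.5.** The map $H_*(\mathcal E_d^\lambda)\to H_*(\mathrm{Map}_d)$ is onto for $d\ge1$, because $\mathrm{Rat}_d=R_{d,d}$ already carries all of the rational homology (Lemma 4.6). For $d=0$ and $b\ge1$, we saw in 5.2 that $B_0$ vanishes below dimension 3. So $H_*(\mathcal P_0^\lambda)\to H_*(\mathcal P_0)$ is onto, and this remains true after multiplying by $S^2$.

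In each case the kernel is the relative homology shifted down by one. Proposition 5.3 and Lemma 5.4 therefore give the formulas in 1.

For $d\ge1$, the kernel lies in dimensions congruent to $b$ modulo 3. It maps into the kernel for $\lambda+1$, which lies in dimensions congruent to $b+1$, and so it maps to zero. For $d=0$ the same argument applies to $\mathcal P_0^\lambda\to\mathcal P_0^{\lambda+1}$, and we multiply by $S^2$. □

**Remark 5.5. (What is not computed)** We have not determined the torsion between the two bounds of Theorem 2.6. Nor have we computed the space of exact solutions of $f^*\sigma=\mu$, which also involves the differential of $f$ and the way in which $\mu$ vanishes. However, the exact solutions lie in every $\mathcal M_\mu^\varepsilon$. So, whatever $\mu$ is, they carry no nonzero class of $H_k(\mathrm{Map}_d;\mathbb Z)$ with $k>3\|\mu\|+2$.

## 6 Appendix

### 6.1 The Thom isomorphism

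**Proof of Lemma 5.1.** For $j=0$ there is nothing to prove. For $j\ge1$, replace $X$ by its part over $\mathcal P_{\le j}$, and let $C$ be the closed subset over $\mathcal P_j$. By Proposition 4.4, the pair $(X,C)$ is locally of the form $(U\times\mathbb R^{c_j},U\times0)$, with normal coordinates pulled back from $\mathcal P$. Both spaces are metrizable and locally contractible, so singular and sheaf cohomology agree.

The local cohomology sheaves along $C$ vanish except in dimension $c_j$, where the coorientation makes the sheaf constant. In particular there is an integral Thom cocycle $\tau$ on $(\mathcal P_{\le j},\mathcal P_{\le j-1})$. We fix it and pull it back to $X$. Let $O$ run through the open neighborhoods of $C$, and consider

$$C^*(C)\longleftarrow\varinjlim C^*(O)\xrightarrow{\ \cup\tau\ }\varinjlim C^{*+c_j}(O,O\setminus C)\longleftarrow C^{*+c_j}(X,X\setminus C).$$

The outer maps are quasi-isomorphisms by tautness and excision. The middle map induces an isomorphism on the stalks of the cohomology sheaves along $C$, and hence on cohomology. All three maps commute with inclusions over $\mathcal P$. □

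### 6.2 Rational functions with unequal degrees

**Proof of Lemma 4.6.** In an affine coordinate, a section of $\mathcal O(m-n)\cup\infty$ is a map $h\colon\mathbb C\to\mathbb{CP}^1$ for which

$$v(h)=\lim_{z\to\infty}h(z)/z^{m-n}$$

exists in $\mathbb{CP}^1$. The map $v$ is a fiber bundle on $\Gamma_{m,n}$, with connected fibers, and it is a submersion on $R_{m,n}$. Write $X_{m,n}$ for the pair $(\Gamma_{m,n},R_{m,n})$, and $X_{m,n}(U)$ for its part where $v\in U$. We make two comparisons.

First, adding multiples of $z^{m-n}$ shows that $X_{m,n}(\mathbb C)\cong\mathbb C\times X_{m,n}(0)$. The pair $X_{m,n}(0)$ contains Segal's pair $X_{n,n}(0)=(\Omega_n^2S^2,\mathrm{Rat}_n^*)$, and the inclusion is a homotopy equivalence on both members. For the rational functions this is division with remainder. For the continuous sections, both spaces are equivalent to the subspace of maps equal to 0 near infinity. By Theorem 1.1, $X_{m,n}(0)$ and $X_{m,n}(\mathbb C)$ have no cohomology in dimensions $\le n$, and no rational cohomology at all if $n\ge1$.

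Second, for $n\ge1$ there is an inclusion $X_{m,n-1}(\mathbb{CP}^1\setminus0)\subset X_{m,n}(\infty)$. The rational functions on the two sides are the same: they are the reduced fractions $p/q$ with $\deg p=m$ and $\deg q<n$. Both spaces of continuous sections are equivalent to the subspace of maps equal to $\infty$ near infinity. So this inclusion is also an equivalence.

The Thom isomorphisms for $\{v=\infty\}$ in $X_{m,n}$ and for $\{v=0\}$ in $X_{m,n-1}$ now give exact sequences

$$H^{i-2}X_{m,n}(\infty)\to H^iX_{m,n}\to H^iX_{m,n}(\mathbb C),$$

$$H^iX_{m,n-1}\to H^iX_{m,n}(\infty)\to H^{i-1}X_{m,n-1}(0).$$

Both members of $X_{m,0}$ are connected, so the first assertion follows by induction on $n$.

The second assertion follows by the same induction, once we know that $X_{m,1}(\infty)$ has no rational cohomology. Its smaller member consists of the polynomials of degree exactly $m$, and retracts to the loop $e^{i\theta}z^m$. Under $h\mapsto1/h$ its larger member is equivalent to $\Omega_m^2S^2$, and the loop lands in $\mathrm{Rat}_m^*$. The resultant winds $-m$ times along this loop. Hence the loop generates $H_1(\mathrm{Rat}_m^*;\mathbb Q)\cong H_1(\Omega^2_mS^2;\mathbb Q)$, and the inclusion is a rational homology equivalence. □

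## References

[AB83] M. F. Atiyah and R. Bott. The Yang–Mills equations over Riemann surfaces. *Philos. Trans. Roy. Soc. London A* 308, 1983.

[Abr98] M. Abreu. Topology of symplectomorphism groups of $S^2\times S^2$. *Invent. Math.* 131, 1998.

[AM00] M. Abreu and D. McDuff. Topology of symplectomorphism groups of rational ruled surfaces. *J. Amer. Math. Soc.* 13, 2000.

[BG03] Y. Brenier and W. Gangbo. $L^p$ approximation of maps by diffeomorphisms. *Calc. Var.* 16, 2003.

[BMW25] J. Block, F. Manin and S. Weinberger. Persistent homology of function spaces. arXiv:2505.16907.

[CCMM91] F. R. Cohen, R. L. Cohen, B. M. Mann and R. J. Milgram. The topology of rational functions and divisors of surfaces. *Acta Math.* 166, 1991.

[CM08] T. H. Colding and W. P. Minicozzi II. Width and finite extinction time of Ricci flow. *Geom. Topol.* 12, 2008.

[Cof04] J. Coffey. Maps with symplectic graphs. arXiv:math/0407221.

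[Cof05] J. Coffey. Failure of the parametric $h$-principle for maps with prescribed Jacobian. arXiv:math/0512126.

[ES70] C. J. Earle and A. Schatz. Teichmüller theory for surfaces with boundary. *J. Differential Geom.* 4, 1970.

[EW76] J. Eells and J. C. Wood. Restrictions on harmonic maps of surfaces. *Topology* 15, 1976.

[GE73] M. Gromov and Y. Eliashberg. Construction of a smooth mapping with a prescribed Jacobian. I. *Funct. Anal. Appl.* 7, 1973.

[Gro85] M. Gromov. Pseudo holomorphic curves in symplectic manifolds. *Invent. Math.* 82, 1985.

[HLS97] H. Hofer, V. Lizan and J.-C. Sikorav. On genericity for holomorphic curves in four-dimensional almost-complex manifolds. *J. Geom. Anal.* 7, 1997.

[Hu46] S.-T. Hu. Concerning the homotopy groups of the components of the mapping space $Y^{S^p}$. *Indag. Math.* 8, 1946.

[MS12] D. McDuff and D. Salamon. *$J$-holomorphic Curves and Symplectic Topology*, second edition. Amer. Math. Soc., 2012.

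[Seg79] G. Segal. The topology of spaces of rational functions. *Acta Math.* 143, 1979.

[SU81] J. Sacks and K. Uhlenbeck. The existence of minimal immersions of 2-spheres. *Ann. of Math.* 113, 1981.

[Top04] P. Topping. Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow. *Ann. of Math.* 159, 2004.
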